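\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ve}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Linear correlations of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study averages of $\prod_j|\zeta(\half+iL_j(x))|^{2\beta_j}$, where the $L_j$ are pairwise independent linear forms, on the Riemann hypothesis. We prove a transference theorem for all real exponents $\beta_j>0$ and all such systems: the conjectured asymptotic formula follows from estimates for twisted moments at a single height, and no rate of convergence is needed. We also prove a sharp restriction estimate for $|\zeta(\half+it)|^{2\beta}$ for every $\beta>0$. For systems of complexity one we establish the required twisted estimates when $\beta_j\in\{1,2\}$. This gives asymptotic formulas for products of arbitrarily many fourth powers of zeta, among them the moment of degree twelve along three-term progressions. The main idea is to turn the moment bounds of Harper and Curran into a majorant of the kind used by Green and Tao.
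\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the family of correlations
\begin{equation}\label{eq:I}
I(T)=\frac1{T^d}\int_{\R^d}W(x/T)\prod_{j=1}^m\big|\zeta\big(\half+i(L_j(x)+\alpha_j)\big)\big|^{2\beta_j}\,dx .
\end{equation}
Here $L_1,\dots,L_m$ are nonzero integer linear forms spanning the dual of $\R^d$, the $\beta_j$ are positive, and $W$ is smooth and compactly supported. The real shifts $\alpha_j$ may depend on $T$. We ask only that $L_j(x)+\alpha_j/T\in[1/B,B]$ on the support of $W$, for some fixed $B$.

For $d=1$ and $L_j(x)=x$ we obtain a smoothed form of Chandee's shifted moments \cite{Chandee}
\[
M_{\bm\alpha,\bm\beta}(T)=\int_T^{2T}\prod_{j=1}^m|\zeta(\half+i(t+\alpha_j))|^{2\beta_j}\,dt .
\]
Following work of Soundararajan \cite{Sound}, Chandee, Harper \cite{Harper}, and Ng, Shen and Wong \cite{NSW}, Curran \cite{Curran} proved on the Riemann hypothesis that for $|\alpha_j|\le T/2$
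\begin{equation}\label{eq:Curran}
M_{\bm\alpha,\bm\beta}(T)\ll T(\log T)^{\beta_1^2+\dots+\beta_m^2}\prod_{j<k}|\zeta(1+1/\log T+i(\alpha_j-\alpha_k))|^{2\beta_j\beta_k}.
\end{equation}
He later obtained the matching lower bound \cite{CurranLB}, and Durkan, Karak and Mahatab \cite{DKM} have extended the upper bound to Dedekind zeta functions. What remains is the asymptotic formula predicted by Keating and Snaith \cite{KS} and by Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}. The classical asymptotic results stop at the fourth moment; see Kovaleva \cite{Kovaleva} for large shifts.

Our aim is to pass from bounds to asymptotics when no two of the $L_j$ are proportional. As in \cite{GT}, the form $L_j$ has \emph{complexity at most $s$} if the other forms can be split into $s+1$ classes, none of which has $L_j$ in its span. The system has complexity at most $s$ if each of its forms does. For example, an arithmetic progression of length $s+2$ has complexity $s$.

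Write $\zeta(z)^\beta=\sum d_\beta(n)n^{-z}$, let $G$ be the Barnes function, and put
\[
\sigma_\beta(p)=\sum_{l\ge0}\frac{d_\beta(p^l)^2}{p^l},\qquad
\gamma_\beta=\frac{G(1+\beta)^2}{G(1+2\beta)}\prod_p\Big(1-\frac1p\Big)^{\beta^2}\sigma_\beta(p).
\]
Thus $\gamma_\beta$ is the Keating--Snaith constant, with $\gamma_1=1$ and $\gamma_2=1/(2\pi^2)$. For pairwise nonproportional forms one expects that, uniformly in the shifts,
\begin{equation}\label{eq:conj}
I(T)=\Big(\fS(\bm\alpha)\,\gamma_{\beta_1}\cdots\gamma_{\beta_m}\int_{\R^d}W+o(1)\Big)(\log T)^{\beta_1^2+\dots+\beta_m^2},
\end{equation}
where
\begin{equation}\label{eq:S}
\fS(\bm\alpha)=\prod_p\fS_p(\bm\alpha),\qquad
\fS_p(\bm\alpha)=\int_{[0,1]^d}\prod_{j=1}^m\frac{|1-p^{-1/2+i\alpha_j}e^{2\pi iL_j(\theta)}|^{-2\beta_j}}{\sigma_{\beta_j}(p)}\,d\theta .
\end{equation}
The product converges absolutely, and $\fS(\bm\alpha)\asymp1$.

\begin{theorem}\label{thm:four}
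Assume the Riemann hypothesis. If $L_1,\dots,L_m$ has complexity at most one and each $\beta_j$ is $1$ or $2$, then \eqref{eq:conj} holds.
\end{theorem}

For instance, if $W$ is supported in $(0,\infty)^2$ and has integral $1$, then
\[
\iint W\Big(\frac tT,\frac hT\Big)\prod_{j=0}^2|\zeta(\half+i(t+jh))|^4\,dt\,dh
\sim\frac{T^2(\log T)^{12}}{(2\pi^2)^3}\prod_p\Big(1+2\sum_{k\ge1}c_2(p^k)^2c_2(p^{2k})\Big),
\]
where $c_2(p^k)=p^{-k/2}(1+k\frac{p-1}{p+1})$. This moment has degree six for each variable of integration, like the sixth moment of zeta. The ratio can be as large as we please. The forms $x_j-x_k$ with $1\le j<k\le n$ and $x_n=0$ have complexity at most one, so the theorem evaluates the mean of $\prod_{j<k}|\zeta(\half+i(x_j-x_k))|^4$, which has degree $2n(n-1)$ in $n-1$ variables.

Theorem \ref{thm:four} is a case of a result for all exponents and all complexities. Let $y=\log\log T$ and
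\[
F_\beta(t)=\frac{|\zeta(\half+it)|^{2\beta}}{(\log T)^{\beta^2}},\qquad
E_\beta(t)=\prod_{p\le y}\frac{|1-p^{-1/2-it}|^{-2\beta}}{\sigma_\beta(p)},\qquad
\Delta_\beta=F_\beta-\gamma_\beta E_\beta .
\]
Let $\mathrm U_1(\beta)$ be the statement that for every $\phi\in C_c^\infty(0,\infty)$
\[
\sup_{\xi\in\R}\Big|\int\phi(t/T)\Delta_\beta(t)e^{-i\xi t}\,dt\Big|=o(T).
\]
This is the Keating--Snaith conjecture with a linear twist. For $s\ge2$ we twist by nilsequences. By a \emph{nilsequence} on a nilmanifold $N/\Gamma$ with a fixed smooth metric we mean a sequence $\psi(n)=\Phi(g^nx)$, where $g\in N$, $x\in N/\Gamma$, and $\Phi$ is $1$-Lipschitz and bounded by $1$. Let $\mathrm U_s(\beta)$ be the statement that for every $B$ and every $s$-step nilmanifold
\[
\int_0^1\sup_{J,\psi}\Big|\sum_{n:\,u+n\in J}\Delta_\beta(u+n)\psi(n)\Big|\,du=o(T),
\]
where $J$ runs over subintervals of $[T/B,BT]$ and $\psi$ over nilsequences on that nilmanifold. These statements involve zeta at only one height.

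\begin{theorem}\label{thm:transfer}
Assume the Riemann hypothesis, and let $\beta_1,\dots,\beta_m>0$ and $s\ge1$.
\begin{enumerate}
\item[(a)] If $\mathrm U_s(\beta_j)$ holds for each $j$, then \eqref{eq:conj} holds for every system of complexity at most $s$.
\item[(b)] If $\mathrm U_1(\beta_j)$ holds for each $j$, then for all $\bm\alpha\in[-T/2,T/2]^m$ outside a set of measure $o(T^m)$
\[
M_{\bm\alpha,\bm\beta}(T)\sim\mathcal A(\bm\alpha)\,T\prod_{j}\gamma_{\beta_j}(\log T)^{\beta_j^2}\prod_{j<k}|\zeta(1+i(\alpha_j-\alpha_k))|^{2\beta_j\beta_k},
\]
where $\mathcal A(\bm\alpha)\asymp1$ is the Euler product \eqref{eq:A}.
\end{enumerate}
\end{theorem}

The case $s=1$ rests on the following strengthening of Harper's theorem.

\begin{theorem}\label{thm:restriction}
Assume the Riemann hypothesis, and let $\beta>0$ and $q>2$. For every measurable function $b$ with $|b|\le1$,
\[
\int_\R\Big|\int_T^{2T}b(t)|\zeta(\half+it)|^{2\beta}e^{-i\xi t}\,dt\Big|^q\,d\xi\ll_{\beta,q}T^{q-1}(\log T)^{q\beta^2}.
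\]
\end{theorem}

When $b=1$ the range $|\xi|\le1/(10T)$ already contributes this much. At $q=2$ the estimate is false, by Plancherel's theorem and the lower bound for the moment of order $4\beta$.

\begin{rmk}
We do not evaluate the sixth moment or any other new unshifted moment. We prove $\mathrm U_s(\beta)$ only for $s=1$ and $\beta\in\{1,2\}$. In the other cases Theorem \ref{thm:transfer} is a reduction: a failure of \eqref{eq:conj} would have to show up at a single height.
\end{rmk}

The difficulty in Theorem \ref{thm:transfer} is that the hypotheses save only $o(1)$. The function $F_\beta$ has bounded mean, but its higher moments are powers of $\log T$, so H\"older's inequality loses too much. Green and Tao \cite{GT} met the same problem for the primes and solved it with a pseudorandom majorant. We obtain a majorant from Harper's argument, in the form developed by Heap, Radziwi\l\l\ and Soundararajan \cite{HRS} and by Curran. All the Dirichlet polynomials there have nonnegative coefficients, and this lets us bound the coefficient of $(a/b)^{it}$ in the majorant by $(ab)^{-1/2+\ve}$, with no loss of logarithms. Because of the small primes the majorant is not close to a constant. The decay of its coefficients takes the place of the $W$-trick.

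We also borrow the following ideas. The proof of Theorem \ref{thm:restriction} follows Bourgain's large values method \cite{Bourgain}, as in \cite{GTres}. For higher complexity we use the densification of Conlon, Fox and Zhao \cite{CFZ}, the device that Manners \cite{Manners} calls stashing, and the inverse theorem of Green, Tao and Ziegler \cite{GTZ}. The twisted fourth moment is known for rational twists of small height \cite{HY,BBLR}, and real twists of the second moment were treated by Li and Radziwi\l\l\ \cite{LR}. To reach all real twists of the fourth moment we shorten the approximate functional equation in the manner of Soundararajan and Young \cite{SY}, and bound the error by \eqref{eq:Curran}.

\section{Preliminary tools and notation}

From now on we assume the Riemann hypothesis and take $T$ large. Implied constants may depend on the forms, the exponents, $B$ and any fixed smooth weights, but not on $T$ or the shifts. We write $\log_j$ for iterated logarithms and $\wh f(\xi)=\int f(t)e^{-i\xi t}\,dt$.

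Our first tool is \cite[Proposition 1]{Harper}, which refines an inequality of Soundararajan. It is stated there for $t\in[T,2T]$; changing $T$ by a bounded factor affects only the $O(1)$.

\begin{lemma}\label{lem:log}
For $t\in[T/B,BT]$ and $(\log T)^3\le X\le T$,
\[
\log|\zeta(\half+it)|\le\operatorname{Re}\Big(\sum_{p\le X}\frac{a_X(p)}{p^{1/2+it}}+\sum_{p\le\log T}\frac1{2p^{1+2it}}\Big)+\frac{\log T}{\log X}+O(1),
\]
where $a_X(p)=p^{-1/\log X}\log(X/p)/\log X\in[0,1]$.
\end{lemma}

The letter $r$ always denotes a positive rational. If $r=a/b$ in lowest terms, its \emph{height} is $H(r)=ab$. Note that $H(rr')\le H(r)H(r')$.

\begin{lemma}\label{lem:spacing}
If $r\ne r'$ have height at most $R$, then $|\log r-\log r'|\gg1/R$.
\end{lemma}

\begin{proof}
If $r=a/b$ and $r'=a'/b'$, then
\[
2\sinh\big(\half|\log r-\log r'|\big)=\frac{|ab'-a'b|}{\sqrt{aba'b'}}\ge\frac1R.\qedhere
\]
\end{proof}

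Define a multiplicative function $c_\beta$ on the positive rationals by
\begin{equation}\label{eq:cdef}
|1-p^{-1/2}e^{i\theta}|^{-2\beta}=\sigma_\beta(p)\sum_{k\in\Z}c_\beta(p^k)e^{ik\theta}.
\end{equation}
For $k\ge0$ we have $\sigma_\beta(p)c_\beta(p^{\pm k})=\sum_ld_\beta(p^l)d_\beta(p^{l+k})p^{-l-k/2}$. With $\beta_*=\max(\beta,1)$,
\[
\frac{d_\beta(p^{l+k})}{d_\beta(p^l)}=\prod_{n=1}^k\Big(1+\frac{\beta-1}{l+n}\Big)\le d_{\beta_*}(p^k),
\]
and so
\begin{equation}\label{eq:cbound}
0\le c_\beta(r)\le d_{\beta_*}(H(r))H(r)^{-1/2}\ll_\ve H(r)^{-1/2+\ve}.
\end{equation}

Fix a small constant $\eta\in(0,1/10]$, on which implied constants may also depend. A \emph{majorant} is a function, depending on $T$, of the form
\[
\nu(t)=\sum_{H(r)\le T^\eta}\nu[r]\,r^{it},
\]
which is nonnegative on $\R$ and satisfies $\nu[r]\ll_\ve H(r)^{-1/2+\ve}$ for every $\ve>0$. Sums and positive multiples of majorants are majorants. We write $\nu_Q$ for the part of the sum with $H(r)\le Q$; it is real valued. A measurable function $f$ is \emph{dominated} if it is supported on $|t|\ll T$ and $|f|\le\nu$ for some majorant $\nu$. Our estimates for dominated functions depend only on the implied constants in this definition.

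Let $E_\beta^*$ be obtained from $E_\beta$ by replacing each factor $(1-p^{-1/2-it})^{-\beta}$ with its truncation $\sum_{l\le y}d_\beta(p^l)p^{-l/2-ilt}$. Each factor changes by a relative error $O(2^{-y/3})$, and the heights that occur are $\exp(O(y^2))=T^{o(1)}$. Hence $E^*_\beta$ is a majorant, and
\begin{equation}\label{eq:Estar}
E_\beta^*=(1+o(1))E_\beta,\qquad 0\le E_\beta^*[r]\le c_\beta(r),\qquad E^*_\beta[r]\to c_\beta(r)\ \text{ for fixed }r.
\end{equation}

Averages of majorants along linear forms are easy to compute. Call $(r_1,\dots,r_m)$ a \emph{relation} if $\sum_j(\log r_j)L_j=0$.

\begin{lemma}\label{lem:forms}
Let $L_1,\dots,L_m$ be pairwise nonproportional nonzero integer forms on $\R^d$. Then the sum of $\prod_jH(r_j)^{-2/5}$ over all relations converges. Suppose that $\eta$ is small in terms of the forms, that $\Psi\in C_c^\infty(\R^d)$, and that $u_j(t)=\sum_{H(r)\le T^\eta}u_j[r]r^{it}$ with $u_j[r]\ll H(r)^{-9/20}$. Then for all real $\alpha_j$
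\[
\frac1{T^d}\int\Psi(x/T)\prod_ju_j(L_j(x)+\alpha_j)\,dx=\Big(\int\Psi\Big)\sum_{\textup{relations}}\prod_ju_j[r_j]r_j^{i\alpha_j}+O(T^{-1}).
\]
In particular this is $O(1)$, and it is $O(Q^{-1/20}+T^{-1})$ if one of the $u_j$ has no terms of height at most $Q$.
\end{lemma}

\begin{proof}
By unique factorization, a tuple is a relation exactly when, for every prime $p$, the exponents $k_j$ of $p$ in $r_j$ satisfy $\sum_jk_jL_j=0$. A nonzero solution has at least three nonzero entries. The first sum is therefore $\prod_p(1+O(p^{-6/5}))$.

Now expand the product of the $u_j$. Each coefficient of the form $\sum_j(\log r_j)L_j$ is the logarithm of a rational of height $T^{O(\eta)}\le T^{1/2}$. If the tuple is not a relation, some coefficient has size $\gg T^{-1/2}$, and the term is $O(T^{-K})$ for every $K$. There are at most $T^m$ tuples, which proves the formula. The last assertion follows since $9/20=2/5+1/20$.
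\end{proof}

We apply this lemma to finitely many systems, determined by the forms in \eqref{eq:I} and by $s$, and we take $\eta$ small enough for all of them.

Let $\cC$ denote complex conjugation. For $k\ge2$ and bounded, compactly supported functions $f_\omega$ indexed by $\omega\in\{0,1\}^k$, put
\[
\langle(f_\omega)\rangle=\frac1{T^{k+1}}\int_{\R^{k+1}}\prod_\omega\cC^{|\omega|}f_\omega(t+\omega\cdot h)\,dt\,dh,\qquad
\|f\|_{U^k}^{2^k}=\langle(f,\dots,f)\rangle .
\]
The Gowers--Cauchy--Schwarz inequality states that $|\langle(f_\omega)\rangle|\le\prod_\omega\|f_\omega\|_{U^k}$; it also holds on $\Z$. These norms are unchanged when $f$ is multiplied by $e^{i\xi t}$, and
\begin{equation}\label{eq:U2}
\|f\|_{U^2}^4=\frac1{2\pi T^3}\int_\R|\wh f(\xi)|^4\,d\xi .
\end{equation}
Our last tool is the inverse theorem of \cite{GTZ}. We have replaced the finitely many nilmanifolds in the original statement by their product.

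\begin{lemma}\label{lem:GTZ}
Given $s\ge1$ and $\delta>0$, there are an $s$-step nilmanifold and a constant $c>0$ with the following property. Suppose that $a:\Z\to\mathbb C$ is bounded by $1$, is supported on $X$ consecutive integers, and satisfies
\[
\sum_{n\in\Z}\sum_{h\in\Z^{s+1}}\prod_{\omega\in\{0,1\}^{s+1}}\cC^{|\omega|}a(n+\omega\cdot h)\ge\delta X^{s+2}.
\]
Then $|\sum_na(n)\psi(n)|\ge cX$ for some nilsequence $\psi$ on that nilmanifold.
\end{lemma}

\section{A majorant for the moments}

\begin{prop}\label{prop:majorant}
For each $\beta>0$ there are a majorant $\nu$, a constant $c>0$ and a set $\B\subset[T/B,BT]$ of measure $O(Te^{-c(\log_2T)^2})$ such that $F_\beta\le\nu$ on $[T/B,BT]\setminus\B$.
\end{prop}

\begin{proof}
Let $\delta\le\eta/8$ be a small constant, chosen below in terms of $\beta$ and $\eta$. Put $X_0=1$, and for $n\ge1$ put
\[
\kappa_n=\frac{e^n}{(\log_2T)^2},\quad X_n=T^{\kappa_n},\quad K_n=\kappa_n^{-3/4},\quad M_n=\lceil10\beta_*K_n\rceil,\quad\ell_n=\Big\lfloor\frac{\eta}{4\kappa_n}\Big\rfloor .
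\]
Let $J$ be the largest index with $\kappa_J\le\delta$. For $1\le n\le j\le J$ define
\[
P_{n,j}(t)=\sum_{X_{n-1}<p\le X_n}\frac{a_{X_j}(p)}{p^{1/2+it}}+1_{n=1}\sum_{p\le\log T}\frac1{2p^{1+2it}},\qquad
N_{n,j}=\sum_{k=0}^{M_n}\frac{(\beta P_{n,j})^k}{k!}.
\]

\emph{The bad set.} Let $\B$ be the set of $t\in[T/B,BT]$ with $|P_{1,l}(t)|>K_1$ for some $l\le J$. The squares of primes contribute $O(\log_3T)$, so on $\B$ the sum over primes exceeds $K_1/2$ in modulus. Its $\ell_1$-th power has length at most $T^{\eta/4}$. The mean value theorem for Dirichlet polynomials gives
\[
\operatorname{meas}(\B)\ll JT\,\ell_1!\Big(\frac{4\log_2T}{K_1^2}\Big)^{\ell_1}\le JT(\eta e^{1/2})^{\ell_1}\le JTe^{-\ell_1}.
\]
This is acceptable, since $J\ll\log_3T$ and $\ell_1\gg(\log_2T)^2$.

\emph{The pointwise bound.} If $|z|\le\beta_*K_n$, the terms of $e^z$ of degree greater than $M_n$ total at most $e^{-M_n}\le e^{-9K_n}|e^z|$. Hence $|P_{n,j}|\le K_n$ implies
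\[
|\exp(\beta P_{n,j})|\le(1-e^{-9K_n})^{-1}|N_{n,j}|,
\]
and the product of the factors $(1-e^{-9K_n})^{-1}$ over $n\le J$ is bounded. Given $t\notin\B$, let $j\le J$ be the largest index such that $|P_{n,l}(t)|\le K_n$ whenever $n\le j$ and $n\le l\le J$. If $j<J$, then $|P_{j+1,l}(t)|>K_{j+1}$ for some $l>j$. Lemma \ref{lem:log} with $X=X_j$ now shows that $F_\beta(t)\le\nu(t)$, where
\begin{equation}\label{eq:nu}
\nu=\frac{C}{(\log T)^{\beta^2}}\sum_{j=1}^Je^{2\beta/\kappa_j}\,\Pi_j\prod_{n\le j}|N_{n,j}|^2 .
\end{equation}
Here $C$ is a large constant, $\Pi_J=1$, and for $j<J$
\[
\Pi_j=\sum_{j<l\le J}|P_{j+1,l}/K_{j+1}|^{2\ell_{j+1}}.
\]

\emph{The heights.} We have $\sum_{n\le J}\kappa_nM_n\le50\beta_*\delta^{1/4}\le\eta/4$ if $\delta$ is small, and $\kappa_n\ell_n\le\eta/4$. So $\nu$ is a sum of squared moduli of Dirichlet polynomials of length at most $T^{\eta/2}$, and only heights up to $T^\eta$ occur.

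\emph{The coefficients.} For series in the $r^{it}$, write $U\prec V$ if each coefficient of $U$ lies between $0$ and the corresponding coefficient of $V$. This relation is preserved by sums, products and conjugation. We have $N_{n,j}\prec\exp(\beta P_{n,j})$ and $\sum_{n\le j}P_{n,j}\prec-\sum_{p\le X_j}\log(1-p^{-1/2-it})$. Therefore
\[
\prod_{n\le j}|N_{n,j}|^2\prec\prod_{p\le X_j}|1-p^{-1/2-it}|^{-2\beta}.
\]
By \eqref{eq:cdef} and Mertens' theorem, the coefficient of $r^{it}$ on the left is $O(c_\beta(r)(\log T)^{\beta^2})$.

Next let $j<J$, and abbreviate $\kappa=\kappa_{j+1}$, $\ell=\ell_{j+1}$ and $\lambda=\sqrt\ell$. Then
\[
|P_{j+1,l}|^{2\ell}\prec\frac{\ell!^2}{\lambda^{2\ell}}\prod_{X_j<p\le X_{j+1}}|\exp(\lambda p^{-1/2-it})|^2 .
\]
In the factor at $p$, the coefficient of $p^{ikt}$ is at most $e^{\ell/p}(\lambda/\sqrt p)^{|k|}$. The sum of $1/p$ over this range is at most $2$, and $\lambda\le\log_2T=p^{o(1)}$. Since $\eta/(8\kappa)\le\ell\le1/\kappa$, the coefficient of $r^{it}$ in $\Pi_j$ is
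\[
\ll_\ve(J-j)\Big(\frac{e^2\ell}{K_{j+1}^2}\Big)^\ell H(r)^{-1/2+\ve}\le e^{1/\kappa}(e^2\delta^{1/2})^{\eta/(8\kappa)}H(r)^{-1/2+\ve}.
\]
For $\delta$ small enough, the right side is at most $e^{-(2e\beta+1)/\kappa}H(r)^{-1/2+\ve}$.

The functions $\Pi_j$ and $\prod_{n\le j}|N_{n,j}|^2$ involve disjoint sets of primes, so each coefficient of their product is a product of one coefficient from each. Also $1/\kappa_j=e/\kappa_{j+1}$ and $1/\kappa_J\le e/\delta$. By \eqref{eq:cbound} and \eqref{eq:nu},
\[
\nu[r]\ll_\ve H(r)^{-1/2+\ve}\Big(e^{2e\beta/\delta}+\sum_{j<J}e^{-1/\kappa_{j+1}}\Big)\ll H(r)^{-1/2+\ve}.\qedhere
\]
\end{proof}

Every moment of $F_\beta$ is $O(T(\log T)^{O(1)})$, by \eqref{eq:Curran} with $m=1$. Cauchy--Schwarz therefore gives, for all fixed $k,K>0$,
\begin{equation}\label{eq:bad}
\int_\B F_\beta(t)^k\,dt\ll T(\log T)^{-K}.
\end{equation}

\section{Moments with a linear twist}

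We first prove the restriction estimate for any dominated function.

\begin{prop}\label{prop:restriction}
If $f$ is dominated and $q>2$, then $\int_\R|\wh f|^q\ll_qT^{q-1}$.
\end{prop}

\begin{proof}
Choose a Schwartz function $\rho\ge0$, with $\wh\rho$ supported in $[-\half,\half]$, such that $\rho(t/T)\ge1$ on the support of $f$. Write $d\mu=T^{-1}\rho(t/T)\,dt$. Then $\int e^{i\xi t}\,d\mu$ is bounded, and it vanishes for $|\xi|\ge1/T$. By Lemma \ref{lem:spacing} we have $\int\nu\,d\mu\ll1$ and $\int\nu^2\,d\mu\ll_\ve T^\ve$. In particular $\wh f\ll T$.

Fix an even integer $k\ge2$ with $q_0=(2k+6)/(k-1)<q$, and put $\lambda_0=T^{-1/(13k)}$. By Plancherel's theorem, the set where $|\wh f|\le\lambda_0T$ contributes
\[
\ll(\lambda_0T)^{q-2}T^{1+\ve}\ll T^{q-1}.
\]

Now let $\lambda_0\le\lambda\ll1$, and let $\xi_1,\dots,\xi_R$ be $1/T$-separated points with $|\wh f(\xi_j)|\ge\lambda T$. We claim that $R\ll\lambda^{-q_0}$. Choose unimodular $\epsilon_j$ so that $g(t)=\sum_j\epsilon_je^{-i\xi_jt}$ satisfies $\int fg\ge\lambda TR$. By Cauchy--Schwarz, for any $Q\ge1$,
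\begin{equation}\label{eq:TT}
\lambda^2R^2\ll\int\nu|g|^2\,d\mu=\int\nu_Q|g|^2\,d\mu+\int(\nu-\nu_Q)|g|^2\,d\mu .
\end{equation}
For each pair $j,j'$, at most one $r$ of height up to $T^\eta$ satisfies $|\xi_j-\xi_{j'}-\log r|<1/T$. The last integral is therefore $O(R^2Q^{-1/3})$.

Suppose that $Q^k\le T^{1/2}$. Then only tuples with $r_1\cdots r_k=1$ contribute to $\int\nu_Q^k\,d\mu$. For these, the numerators and the denominators have the same product $n\le Q^k$. Using $\nu[r]\ll H(r)^{-1/2+1/(2k)}$, we get
\[
\int\nu_Q^k\,d\mu\ll Q^{1/2}\sum_{n\le Q^k}\frac{d_k(n)^2}n\ll Q .
\]
Since $|g|\le R$ and $\int|g|^2\,d\mu\ll R$, H\"older's inequality turns \eqref{eq:TT} into
\[
\lambda^2R^2\ll Q^{1/k}R^{1+1/k}+Q^{-1/3}R^2 .
\]
Take $Q=C\lambda^{-6}$ with $C$ large. This is allowed because $\lambda\ge\lambda_0$, and it gives the claim. Hence the set where $|\wh f|\ge\lambda T$ has measure $O(\lambda^{-q_0}/T)$. Summing over dyadic $\lambda$ finishes the proof.
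\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:restriction}]
The restriction of $bF_\beta$ to $[T,2T]\setminus\B$ is dominated, so Proposition \ref{prop:restriction} applies to it. The restriction to $\B$ satisfies the same bound, by the Hausdorff--Young inequality and \eqref{eq:bad}.
\end{proof}

Taking $q=3$ in Proposition \ref{prop:restriction} and using \eqref{eq:U2}, we see that for dominated $f$
\begin{equation}\label{eq:U2inverse}
\|f\|_{U^2}^4\ll T^{-1}\sup_\xi|\wh f(\xi)| .
\end{equation}
For the second and fourth powers we can locate all the large Fourier coefficients.

\begin{prop}\label{prop:U1}
The statements $\mathrm U_1(1)$ and $\mathrm U_1(2)$ are true.
\end{prop}

\begin{proof}
Let $\beta\in\{1,2\}$ and $\phi\in C_c^\infty(0,\infty)$. Fix a small $\ve>0$ and a large $Q$. In this proof implied constants are independent of $\ve$ and $Q$, and $T$ is large in terms of both. Put $Y=T^{\beta-\ve}$, and for $t\asymp T$ define
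\[
A(t)=\frac1{2\pi i}\int_{(1)}\zeta(\half+z+it)^\beta\zeta(\half+z-it)^\beta\,Y^ze^{z^2}\frac{dz}z .
\]

We first compare $2A(t)$ with $|\zeta(\half+it)|^{2\beta}$. Write $\zeta(\half+iu)=e^{-i\theta(u)}Z(u)$, where $Z$ is Hardy's function. Move the contour to the imaginary axis, collecting half the residue at $z=0$. The poles at $z=\half\pm it$ are negligible. Pairing $z=i\tau$ with $z=-i\tau$ gives
\[
2A(t)-|\zeta(\half+it)|^{2\beta}=\frac1\pi\int_\R\big(Z(t+\tau)Z(t-\tau)\big)^\beta\,\frac{\sin\vartheta(\tau)}\tau\,e^{-\tau^2}\,d\tau+O(T^{-1}),
\]
where $\vartheta(\tau)=\tau\log Y-\beta(\theta(t+\tau)-\theta(t-\tau))$. The range $|\tau|>\log T$ contributes $O(T^{-1})$. In the remaining range $\theta'=\half\log T+O(1)$, so
\[
|\sin\vartheta(\tau)|\le|\vartheta(\tau)|^{1/4}\ll(\ve|\tau|\log T)^{1/4}.
\]
For these $\tau$, we apply \eqref{eq:Curran} with two exponents equal to $\beta/2$ and obtain
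\[
\int|\phi(t/T)|\,|Z(t+\tau)Z(t-\tau)|^\beta\,dt\ll T(\log T)^{\beta^2}(1+|\tau|)^4\min\big(1,(|\tau|\log T)^{-1/2}\big).
\]
Integration over $\tau$ yields
\begin{equation}\label{eq:truncate}
\int|\phi(t/T)|\,\Big|F_\beta(t)-\frac{2A(t)}{(\log T)^{\beta^2}}\Big|\,dt\ll\ve^{1/4}T .
\end{equation}

Expanding the Dirichlet series gives $2A(t)(\log T)^{-\beta^2}=\sum_rw(r)r^{it}$, where for coprime $a,b$
\[
w(a/b)=\frac2{\sqrt{ab}\,(\log T)^{\beta^2}}\sum_{n\ge1}\frac{d_\beta(an)d_\beta(bn)}nV\Big(\frac{abn^2}Y\Big),\qquad
V(x)=\frac1{\sqrt{4\pi}}\int_{\log x}^\infty e^{-u^2/4}\,du .
\]
Since $d_\beta(an)\le d_\beta(a)d_\beta(n)$, we have $w(r)\ll d_\beta(H(r))H(r)^{-1/2}$. By the rapid decay of $V$, the terms with $H(r)>T^{2-\ve/2}$ total $o(1)$.

Let $a_1=1$ and $a_2=6/\pi^2$. For fixed $r=a/b$, the Euler product shows that
\[
\frac1{\sqrt{ab}}\sum_n\frac{d_\beta(an)d_\beta(bn)}{n^{1+z}}\sim a_\beta c_\beta(r)z^{-\beta^2}\qquad(z\to0^+).
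\]
Karamata's Tauberian theorem then gives
\begin{equation}\label{eq:wlimit}
w(r)\to\frac{2a_\beta c_\beta(r)}{(\beta^2)!}\Big(\frac{\beta-\ve}2\Big)^{\beta^2}=(1-\ve/\beta)^{\beta^2}\gamma_\beta c_\beta(r).
\end{equation}

By \eqref{eq:Estar} and \eqref{eq:truncate}, uniformly in $\xi$,
\[
\frac1T\int\phi(t/T)\Delta_\beta(t)e^{-i\xi t}\,dt=\sum_{H(r)\le T^{2-\ve/2}}\big(w(r)-\gamma_\beta E^*_\beta[r]\big)\wh\phi\big(T(\xi-\log r)\big)+O(\ve^{1/4}).
\]
Lemma \ref{lem:spacing} shows that
\[
\sum_{H(r)\le R}\big|\wh\phi\big(T(\xi-\log r)\big)\big|\ll1+R/T .
\]
The terms with $H(r)\le Q$ thus contribute $O(\ve)$, by \eqref{eq:Estar} and \eqref{eq:wlimit}. A dyadic range $H(r)\asymp R$ contributes $O(R^{-1/3}+R^{1/2}T^{-1+\ve/8})$, by the divisor bound. The whole expression is therefore $O(\ve^{1/4}+Q^{-1/3}+T^{-\ve/8})$. Let $T\to\infty$, and then let $\ve\to0$ and $Q\to\infty$.
\end{proof}

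\section{Moments along linear forms}

For pairwise nonproportional nonzero integer forms $L_j$ on $\R^d$, write
\[
\Lambda(f_1,\dots,f_m)=\frac1{T^d}\int_{\R^d}\prod_{j=1}^mf_j(L_j(x)+\alpha_j)\,dx .
\]
We assume that the integrand is supported on $|x|\ll T$. This is automatic if the forms span, $\alpha_j\ll T$, and all the $f_j$ are dominated. The next result is a version for our majorants of the generalized von Neumann theorem of \cite{GT}.

\begin{prop}\label{prop:vN}
Suppose that $L_1$ has complexity at most $k-1$, where $k\ge2$, and that $f_2,\dots,f_m$ are dominated by $\nu$. Let $Q\ge1$.
\begin{enumerate}
\item[(i)] If $f_1=\nu-\nu_Q$, then $|\Lambda|^{2^k}\ll Q^{-1/20}+T^{-1}$.
\item[(ii)] If $f_1$ is dominated by $\nu$, then $|\Lambda|^{2^k}\ll Q^{-1/40}+T^{-1/2}+Q^{O(1)}\|f_1\|_{U^k}^{2^k}$.
\end{enumerate}
\end{prop}

\begin{proof}
After an integral linear substitution we may suppose that $L_1(x)$ is a multiple of $x_1$. Write $x=(x_1,x')$. Every other form then depends on $x'$. By the complexity assumption there are integer vectors $v_1,\dots,v_k$ such that $L_1$ vanishes at none of them, while each other form vanishes at one or more. Put $S_j=\{n:L_j(v_n)\ne0\}$. Thus $S_j=\{1,\dots,k\}$ only for $j=1$.

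Replace $x$ by $x+\sum_ny_nv_n$, and average over independent variables $y_n$ having smooth compactly supported densities at scale $T$. The integrand is still supported on $|x|\ll T$. We may therefore also give the coordinates of $x$ independent smooth compactly supported densities at scale $T$, constant on the relevant range. Up to a constant factor, $\Lambda$ is now an expectation $\Ex$ over $x$ and $y$.

For $A\subset\{1,\dots,k\}$, replace each $y_n$ with $n\in A$ by two independent copies $y_n^0,y_n^1$. For $\omega\in\{0,1\}^{A\cap S_j}$, let $t_j^\omega$ be the argument $L_j(x)+\sum_nL_j(v_n)y_n+\alpha_j$ of $f_j$, with the copies specified by $\omega$. Define
\[
\Lambda_A=\Ex\prod_{j:\,A\subset S_j}\ \prod_{\omega\in\{0,1\}^A}\cC^{|\omega|}f_j(t_j^\omega)\prod_{j:\,A\not\subset S_j}\ \prod_{\omega\in\{0,1\}^{A\cap S_j}}\nu(t_j^\omega).
\]
The linear parts of the $t_j^\omega$ are pairwise nonproportional. For different $j$ this is seen from the variables $x$. For equal $j$ they have the same nonzero $x$-part and different $y$-parts.

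Let $n\notin A$. The factors with $n\notin S_j$ do not involve $y_n$, and their product is bounded in modulus by $U=\prod_{j:\,n\notin S_j}\prod_\omega\nu(t_j^\omega)$. Cauchy--Schwarz with the weight $U$ gives
\[
|\Lambda_A|^2\le(\Ex U)\,\Lambda_{A\cup\{n\}},
\]
and $\Ex U\ll1$ by Lemma \ref{lem:forms}. After $k$ steps we reach
\begin{equation}\label{eq:box}
|\Lambda|^{2^k}\ll\Ex\big(\Box f_1\cdot\cW\big),
\end{equation}
where
\[
\Box f_1=\prod_{\omega\in\{0,1\}^k}\cC^{|\omega|}f_1(t_1^\omega),\qquad\cW=\prod_{j\ge2}\prod_{\omega\in\{0,1\}^{S_j}}\nu(t_j^\omega).
\]
We have not yet used any bound for $f_1$. Part (i) follows by applying Lemma \ref{lem:forms} to \eqref{eq:box}.

For (ii), let $\cW_Q$ be $\cW$ with every $\nu$ replaced by $\nu_Q$. Since $\Box f_1$ does not depend on $x'$,
\[
\big|\Ex\big(\Box f_1\cdot(\cW-\cW_Q)\big)\big|^2\le\Ex(\Box\nu)\cdot\Ex\big(\Box\nu\cdot(\Ex_{x'}(\cW-\cW_Q))^2\big).
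\]
Expand the inner square using two copies of $x'$. The resulting forms are still pairwise nonproportional, because every $L_j$ with $j\ge2$ depends on $x'$. Moreover $\cW-\cW_Q$ is a sum of $O(1)$ products, each containing a factor $\nu-\nu_Q$. By Lemma \ref{lem:forms} the right side is $O(Q^{-1/20}+T^{-1})$.

It remains to bound $\Ex(\Box f_1\cdot\cW_Q)$. The function $\cW_Q$ is a sum of $O(Q^{O(1)})$ linear phases with bounded coefficients. Fix $x'$ and the $y_n^0$, and change variables to $t=t_1^{(0,\dots,0)}$ and $h_n=L_1(v_n)(y_n^1-y_n^0)$. After Fourier inversion of the smooth densities, we are left with integrals
\[
\frac1{T^{k+1}}\int e^{i(\xi_0t+\xi_1h_1+\dots+\xi_kh_k)}\prod_\omega\cC^{|\omega|}f_1(t+\omega\cdot h)\,dt\,dh .
\]
The phase is a product of linear phases in $t,t+h_1,\dots,t+h_k$. By the Gowers--Cauchy--Schwarz inequality each integral is at most $\|f_1\|_{U^k}^{2^k}$ in modulus.
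\end{proof}

For $k=2$ we control the Gowers norm by \eqref{eq:U2inverse}. For larger $k$ we need an inverse theorem for dominated functions.

\begin{prop}\label{prop:inverse}
Let $s\ge2$ and $\delta>0$ be fixed, and let $f$ be dominated with $\|f\|_{U^{s+1}}\ge\delta$. There is an $s$-step nilmanifold, independent of $T$, such that for large $T$
\[
\int_0^1\sup_{J,\psi}\Big|\sum_{n:\,u+n\in J}f(u+n)\psi(n)\Big|\,du\gg_\delta T,
\]
where $J$ runs over intervals and $\psi$ over nilsequences on that nilmanifold.
\end{prop}

\begin{proof}
Put $k=s+1$. Call a measurable function \emph{structured} if it is the restriction to an interval $|t|\ll T$ of a function $\Phi$ for which every sequence $n\mapsto\Phi(u+n)$ is a nilsequence on one fixed $s$-step nilmanifold. Structured functions are dominated by the majorant $1$.

We claim the following. If the $f_\omega$ are dominated and $|\langle(f_\omega)\rangle|\ge\delta$, then any one of them can be replaced by a structured function so that the inner product remains $\gg_\delta1$ in modulus. By the symmetries of the cube it is enough to treat $\omega=0$. Put
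\[
D(t)=\frac1{T^k}\int_{\R^k}\prod_{\omega\ne0}\cC^{|\omega|}f_\omega(t+\omega\cdot h)\,dh,
\]
so that the inner product is $T^{-1}\int f_0D$. Since $t=(t+h_1)+(t+h_2)-(t+h_1+h_2)$, the integrand vanishes unless $t,h\ll T$. The forms $\omega\cdot h$ with $\omega\ne0$ are pairwise nonproportional. Lemma \ref{lem:forms}, with $t$ as a shift, therefore gives $D\ll1$.

By Cauchy--Schwarz, $\delta^2T\ll\int\nu|D|^2$. The quantity $T^{-1}\int(\nu-\nu_Q)|D|^2$ is an average $\Lambda$ over the forms $t$, $t+\omega\cdot h$ and $t+\omega\cdot h'$ with $\omega\ne0$. These are pairwise nonproportional, so the form $t$ has finite complexity. By Proposition \ref{prop:vN}(i) we may fix $Q=Q(\delta)$ so large that $\delta^2T\ll\int\nu_Q|D|^2$. As $\nu_Q\ll_Q1$, it follows that
\[
\frac1T\int|D|^2\gg_\delta1 .
\]
The left side is the inner product with $f_0$ replaced by $\overline D$. Lemma \ref{lem:forms} gives $\|f_\omega\|_{U^k}\ll1$, so the Gowers--Cauchy--Schwarz inequality yields $\|D\|_{U^k}\gg_\delta1$.

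In the integral defining $\|D\|_{U^k}$, split $t$ and $h$ into integer and fractional parts, and apply the Gowers--Cauchy--Schwarz inequality on $\Z$. Bound all the factors trivially except the one with $\omega=0$. We find a set of $u\in[0,1)$ of measure $\gg_\delta1$ for which a fixed multiple of $n\mapsto D(u+n)$ satisfies the hypothesis of Lemma \ref{lem:GTZ}, with $X\asymp T$ and a parameter $\gg_\delta1$. For these $u$ choose a nilsequence $\psi_u$ with
\[
\operatorname{Re}\sum_nD(u+n)\psi_u(n)\gg_\delta T,
\]
and for the other $u$ put $\psi_u=0$. The choice can be made from a countable dense family, and hence measurably. Define $\Phi(u+n)=\psi_u(n)$, and restrict $\Phi$ to an interval containing the support of $D$. This proves the claim.

Start with $f_\omega=f$ for all $\omega$, and apply the claim at each $\omega\ne0$ in turn. Only $h\ll T$ contribute to the final inner product, so for some $h$
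\[
\Big|\int f(t)\prod_{\omega\ne0}\cC^{|\omega|}f_\omega(t+\omega\cdot h)\,dt\Big|\gg_\delta T .
\]
On each coset $u+\Z$ the product over $\omega$ is, up to a bounded factor, a nilsequence on the product nilmanifold restricted to an interval. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}(a)]
If $s=1$, take $\phi\in C_c^\infty(0,\infty)$ with $0\le\phi\le1$ and $\phi=1$ on $[1/B,B]$. If $s\ge2$, let $\phi$ be the indicator function of that interval. Apply Proposition \ref{prop:majorant} on the support of $\phi(t/T)$ to each $\beta_j$, and call the bad sets $\B_j$. Put
\[
f_j(t)=\phi(t/T)F_{\beta_j}(t)1_{t\notin\B_j},\qquad g_j(t)=\gamma_{\beta_j}\phi(t/T)E^*_{\beta_j}(t).
\]
These functions and their differences are dominated by a single majorant. By \eqref{eq:Estar} and \eqref{eq:bad}, the function $f_j-g_j$ differs from $\phi(t/T)\Delta_{\beta_j}$ by $o(T)$ in $L^1$. Hence $\mathrm U_s(\beta_j)$, together with \eqref{eq:U2inverse} or Proposition \ref{prop:inverse}, gives
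\begin{equation}\label{eq:small}
\|f_j-g_j\|_{U^{s+1}}=o(1).
\end{equation}

Let $\Lambda_W$ denote $\Lambda$ with the extra weight $W(x/T)$. By H\"older's inequality and \eqref{eq:bad},
\[
I(T)(\log T)^{-\beta_1^2-\dots-\beta_m^2}=\Lambda_W(f_1,\dots,f_m)+o(1).
\]
Write $W$ as a Fourier integral. Since the forms span, each linear phase in $x$ can be absorbed into the $m$ functions, without changing their moduli or their Gowers norms. So Proposition \ref{prop:vN}(ii) also applies to $\Lambda_W$. Replace $f_j$ by $g_j$ one index at a time and use \eqref{eq:small}, letting first $T$ and then $Q$ tend to infinity. We obtain
\[
\Lambda_W(f_1,\dots,f_m)=\Lambda_W(g_1,\dots,g_m)+o(1).
\]
Finally, Lemma \ref{lem:forms}, \eqref{eq:cbound}, \eqref{eq:Estar} and dominated convergence give, uniformly in the shifts,
\[
\Lambda_W(g_1,\dots,g_m)=\gamma_{\beta_1}\cdots\gamma_{\beta_m}\Big(\int W\Big)\sum_{\text{relations}}\prod_jc_{\beta_j}(r_j)r_j^{i\alpha_j}+o(1).
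\]
The sum is an absolutely convergent Euler product, and by \eqref{eq:cdef} its factor at $p$ is $\fS_p(\bm\alpha)$. Each factor is an integral of a function bounded away from zero, so $\fS(\bm\alpha)\asymp1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}(b)]
Keep the notation above, with $s=1$ and $B=3$. For dominated functions $u_1,\dots,u_m$ consider
\[
\frac1{T^m}\int_{\R^m}\Big|\frac1T\int_T^{2T}\prod_ju_j(t+\alpha_j)\,dt\Big|^2\,d\bm\alpha .
\]
This is an average $\Lambda$ in the variables $t,t',\bm\alpha$, over the forms $t$, $t'$, $t+\alpha_j$ and $t'+\alpha_j$. The form $t+\alpha_j$ has complexity at most one, as we see by splitting the others according to whether they involve $t$. By \eqref{eq:small} and Proposition \ref{prop:vN}(ii), the average is $o(1)$ if some $u_j$ equals $f_j-g_j$. The bad sets are negligible on average over $\bm\alpha$, by \eqref{eq:bad}. Hence, outside a set of measure $o(T^m)$,
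\[
\frac{M_{\bm\alpha,\bm\beta}(T)}{T\prod_j\gamma_{\beta_j}(\log T)^{\beta_j^2}}=\frac1T\int_T^{2T}\prod_jE^*_{\beta_j}(t+\alpha_j)\,dt+o(1)=(1+o(1))\prod_{p\le y}\fS_p(\bm\alpha)+o(1).
\]
Here $\fS_p$ is given by \eqref{eq:S} with $d=1$ and $L_j(\theta)=\theta$, and the last step holds because the heights in $E^*_{\beta_j}$ are $T^{o(1)}$.

We have $\fS_p(\bm\alpha)=1+\sum_{j\ne k}\beta_j\beta_kp^{-1+i(\alpha_j-\alpha_k)}+O(p^{-3/2})$. So the product
\begin{equation}\label{eq:A}
\mathcal A(\bm\alpha)=\prod_p\Big(\fS_p(\bm\alpha)\prod_{j<k}|1-p^{-1-i(\alpha_j-\alpha_k)}|^{2\beta_j\beta_k}\Big)
\end{equation}
converges absolutely and uniformly, and $\mathcal A(\bm\alpha)\asymp1$. By Littlewood's classical approximation, $\zeta(1+i\tau)$ is asymptotic to its Euler product over $p\le(\log T)^3$ when $\sqrt T\le|\tau|\le T$. The mean value theorem then shows that $\log|\zeta(1+i\tau)|$ has bounded mean square in this range, and that it differs from $-\sum_{p\le y}\log|1-p^{-1-i\tau}|$ by $o(1)$ in mean square. Applying this to each difference $\alpha_j-\alpha_k$ proves (b).
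\end{proof}

Theorem \ref{thm:four} now follows from Theorem \ref{thm:transfer}(a) and Proposition \ref{prop:U1}.

\begin{thebibliography}{99}

\bibitem{BBLR} S. Bettin, H. M. Bui, X. Li and M. Radziwi\l\l, \emph{A quadratic divisor problem and moments of the Riemann zeta-function}, J. Eur. Math. Soc. 22 (2020).

\bibitem{Bourgain} J. Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J. Math. 67 (1989).

\bibitem{Chandee} V. Chandee, \emph{On the correlation of shifted values of the Riemann zeta function}, Q. J. Math. 62 (2011).

\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015).

\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).

\bibitem{Curran} M. J. Curran, \emph{Correlations of the Riemann zeta function}, arXiv:2303.10123.

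\bibitem{CurranLB} M. J. Curran, \emph{Lower bounds for shifted moments of the Riemann zeta function}, preprint (2024).

\bibitem{DKM} B. Durkan, N. Karak and K. Mahatab, \emph{Sharp upper bounds for moments of Dedekind zeta functions}, arXiv:2606.27516.

\bibitem{GTres} B. Green and T. Tao, \emph{Restriction theory of the Selberg sieve, with applications}, J. Th\'eor. Nombres Bordeaux 18 (2006).

\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).

\bibitem{Harper} A. J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.

\bibitem{HRS} W. Heap, M. Radziwi\l\l\ and K. Soundararajan, \emph{Sharp upper bounds for fractional moments of the Riemann zeta function}, Q. J. Math. 70 (2019).

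\bibitem{HY} C. P. Hughes and M. P. Young, \emph{The twisted fourth moment of the Riemann zeta function}, J. Reine Angew. Math. 641 (2010).

\bibitem{KS} J. P. Keating and N. C. Snaith, \emph{Random matrix theory and $\zeta(1/2+it)$}, Comm. Math. Phys. 214 (2000).

\bibitem{Kovaleva} V. Kovaleva, \emph{Correlations of the squares of the Riemann zeta on the critical line}, arXiv:2401.13725.

\bibitem{LR} X. Li and M. Radziwi\l\l, \emph{The Riemann zeta function on vertical arithmetic progressions}, Int. Math. Res. Not. (2015).

\bibitem{Manners} F. Manners, \emph{True complexity and iterated Cauchy--Schwarz}, preprint (2021).

\bibitem{NSW} N. Ng, Q. Shen and P.-J. Wong, \emph{Shifted moments of the Riemann zeta function}, arXiv:2206.03350.

\bibitem{Sound} K. Soundararajan, \emph{Moments of the Riemann zeta function}, Ann. of Math. 170 (2009).

\bibitem{SY} K. Soundararajan and M. P. Young, \emph{The second moment of quadratic twists of modular $L$-functions}, J. Eur. Math. Soc. 12 (2010).

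\end{thebibliography}

\end{document}
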